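\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\fz}{\mathcal{F}}
\newcommand{\cj}{\mathcal{C}_1}
\newcommand{\hx}{\mathcal{X}}
\newcommand{\lipz}{\mathrm{Lip}_0}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Products of trees and solvable groups]{Products of trees, solvable groups and their Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
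\subjclass[2020]{Primary 46B03; Secondary 20F16, 20F65, 46B85}
\keywords{Lipschitz-free spaces, products of trees, lamplighter group, solvable groups, universal spaces.}

\begin{abstract}
We compute, up to isomorphism, the Lipschitz-free spaces of the product of two trivalent trees, of all finitely generated solvable groups of exponential growth, and of all cocompact lattices of higher rank. Each is the $\ell_1$-sum of a dense sequence of finite-dimensional normed spaces.
\end{abstract}

\maketitle

\section{Introduction}

Given a metric space $M$ with a base point $0$, let $\lipz(M)$ be the Banach space of real Lipschitz functions on $M$ with $f(0)=0$, normed by the Lipschitz constant. The evaluations $\delta_x$ span a predual of $\lipz(M)$, the Lipschitz-free space $\fz(M)$. Equivalently, $\fz(M)$ is the completion of the finitely supported measures of total mass zero for the transportation cost norm
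$$\|\mu\|=\sup\Big\{\int f\,d\mu \ :\ f \text{ is $1$-Lipschitz}\Big\}.$$
This norm does not change when $M$ is enlarged. A Lipschitz map $\Phi$ from $M$ into a Banach space induces an operator $\widehat\Phi:\mu\mapsto\int\Phi\,d\mu$ on $\fz(M)$, whose norm is the Lipschitz constant of $\Phi$ (see \cite{GK}).

Godard \cite{God} proved that $\fz(M)$ embeds isometrically into an $L_1$-space exactly when $M$ is a subset of an $\rr$-tree. Products behave differently: by a theorem of Naor and Schechtman \cite{NS}, the free space of a product of two lines does not embed into $L_1$ even isomorphically (see \cite{GO} for sharp estimates). Away from trees, it is hard to identify free spaces. Candido, C\'uth and Doucha \cite{CCD} raised the problem for finitely generated groups with their word metrics, and Gartland \cite{Gar} showed that every infinite hyperbolic group has a free space isomorphic to $\ell_1$.

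We solve this problem for several large classes of non-hyperbolic spaces, and the answer is the same for all of them. Fix a sequence $(E_n)$ of finite-dimensional normed spaces such that, for each $\eps>0$, every finite-dimensional normed space is $(1+\eps)$-isomorphic to infinitely many $E_n$. Johnson's space \cite{J1} is
$$\cj=\Big(\sum_n E_n\Big)_{\ell_1}.$$
Let $T$ be the vertex set of the $3$-regular tree. Whereas $\fz(T)$ is isometric to $\ell_1$, we prove that \emph{$\fz(T\times T)$ is isomorphic to $\cj$} (Corollary \ref{product}). Our main result is that \emph{$\fz(G)$ is isomorphic to $\cj$ for every finitely generated solvable group $G$ of exponential growth} (Theorem \ref{solvable}). The same holds for $SL_n(\zz)$ with $n\geq3$, and for all products of two non-amenable finitely generated groups. For cocompact lattices of symmetric spaces of non-compact type the classification is complete: \emph{the free space is $\ell_1$ in rank one and $\cj$ in higher rank} (Theorem \ref{lattices}).

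Thus $\zz_2\wr\zz$, the Baumslag--Solitar group $BS(1,2)$, $F_2\times F_2$ and $SL_3(\zz)$ have isomorphic free spaces. This space has no finite cotype, and it contains a complemented copy of the free space of every finitely generated group.

The closest precedents are due to Bourgain \cite{Bou}, who found the spaces $\ell_\infty^n$ uniformly in the free spaces of Hamming cubes of unbounded dimension, and to Andoni, Naor and Neiman \cite{ANN}, who embedded the $1/p$-snowflake of every finite metric space into the $p$-Wasserstein space of $\rr^3$ for $p>1$. We borrow from \cite{ANN} the idea of simulating a graph with wires along which transport is almost free. Their wires are cheap because $p>1$. Ours are cheap because $N$ copies of the graph, placed at different scales, share them: the flows along the wires add up to order $\sqrt N$, while the jumps between wires add up to order $N$.

\section{Preliminaries}

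This section reduces the identification of $\fz(M)$ with $\cj$ to a statement about finite graphs. Banach spaces are real. A connected graph is identified with its vertex set, with the path metric in which edges have length $1$.

\begin{defn}
A Banach space $E$ is a \emph{$K$-factor} of $X$ if there are operators $U:E\to X$ and $W:X\to E$ with $WU=\id_E$ and $\|U\|\,\|W\|\leq K$. We call $X$ \emph{locally universal} if, for some $K$, every finite-dimensional normed space is a $K$-factor of $X$.
\end{defn}

A space with a locally universal complemented subspace is clearly locally universal.

\begin{prop}\label{graphs}
For a metric space $M$, the following are equivalent.

\textup{(1)} $\fz(M)$ is locally universal.

\textup{(2)} $\lipz(M)$ is locally universal.

\textup{(3)} For some $K$, the space $\fz(H)$ is a $K$-factor of $\fz(M)$ for every finite connected graph $H$.
\end{prop}

\begin{proof}
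Condition (1) implies (3) trivially, and implies (2) by taking adjoints.

(2) $\Rightarrow$ (1). Put $X=\fz(M)$, and let $U:E\to X^*$ and $W:X^*\to E$ satisfy $WU=\id_E$, with $E$ finite-dimensional. Local reflexivity gives $R:W^*(E^*)\to X$ of norm at most $2$ which preserves the pairing with $U(E)$. Then $(U^*|_X)RW^*=\id_{E^*}$.

(3) $\Rightarrow$ (1). Let $E$ be finite-dimensional. By \cite[Theorem 3.1]{GK}, the barycenter map $\fz(E)\to E$ has a linear isometric right inverse. A small perturbation gives a right inverse of norm at most $2$ with values in $\fz(A)$, for some finite $A\subset E$. So $E$ is a $2$-factor of $\fz(A)$. For large $t$, the metric $\lceil td\rceil$ on $A$ is $2$-equivalent to $td$. Give $A$ this integer metric, and join each pair of its points by a new path whose length is their distance. The resulting graph $H$ contains $A$ isometrically. Interpolating affinely along the paths extends $\delta:A\to\fz(A)$ to a $1$-Lipschitz map on $H$. Hence $E$ is a $4$-factor of $\fz(H)$.
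\end{proof}

We shall use an extension theorem of Lang and Schlichenmaier \cite[Theorem 1.6]{LS}. Its constant depends only on the parameters in the definition of the Nagata dimension, which pass to subsets; see also \cite{NSi}. We only need to know that finiteness of this dimension is a bi-Lipschitz invariant, and that it holds for $\rr^3$ and for $T\times T$ \cite{LS}.

\begin{thm}[Lang--Schlichenmaier]\label{extension}
Let $Y\subset M$ have finite Nagata dimension. There is a constant $\kappa$ such that every $L$-Lipschitz map from a subset of $Y$ into a Banach space has a $\kappa L$-Lipschitz extension to $M$. In particular, $\fz(Z)$ is a $\kappa$-factor of $\fz(M)$ for every nonempty $Z\subset Y$.
\end{thm}

A metric space is \emph{locally finite} if its balls are finite. The next proof uses Kalton's decomposition into annuli \cite{Kal}.

\begin{prop}\label{johnson}
If $M$ is locally finite, then $\fz(M)$ is isomorphic to a complemented subspace of $\cj$. If in addition $\fz(M)$ is locally universal, it is isomorphic to $\cj$.
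\end{prop}

\begin{proof}
Write $|x|=d(0,x)$. For a $1$-Lipschitz function $\theta:\rr\to[0,1]$, put $Q_\theta\delta_x=\theta(\log|x|)\delta_x$ for $x\neq0$. If $0<|x|\leq|y|$, then
$$|x|\,\big|\theta(\log|y|)-\theta(\log|x|)\big|\leq|y|-|x|\leq d(x,y).$$
So $Q_\theta$ is an operator on $\fz(M)$ of norm at most $2$. It has finite rank if $\theta$ vanishes near $+\infty$. A sum of disjointly supported $2$-Lipschitz functions is $4$-Lipschitz. By duality, if the sets $\{\theta_n>0\}$ are pairwise disjoint, then
\begin{equation}\label{annuli}
\sum_n\|Q_{\theta_n}\mu\|\leq4\|\mu\|.
\end{equation}

Take $\theta_n(s)=(1-|s-n|)_+$ for $n\in\zz$, and apply \eqref{annuli} to even and odd $n$ separately. The map $\mu\mapsto(Q_{\theta_n}\mu)_n$ is then bounded from $\fz(M)$ into an $\ell_1$-sum of finite-dimensional spaces, and summation is a left inverse. Such a sum is isomorphic to a complemented subspace of $\cj$. This proves the first assertion.

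Suppose now that $\fz(M)$ is locally universal with constant $K$. Let $E$ be finite-dimensional and $a\in\rr$. We claim that there are a function $\theta$ as above, with compact support in $(a,\infty)$, and operators $U:E\to\fz(M)$, $W:\fz(M)\to E$, such that
$$WQ_\theta U=\id_E,\qquad\|U\|\leq1,\qquad\|W\|\leq2K.$$
Let $\eta$ equal $1$ up to $a+1$, vanish from $a+2$ on, and be affine in between. Let $m$ be the rank of $Q_\eta$, and take $p>8Km$. Factor the identity of $\ell_1^p(E)$ through $\fz(M)$ as $W'U'$, with $\|U'\|\leq1$ and $\|W'\|\leq K$. Denote the components of these operators by $U'_i$ and $W'_i$. The nuclear norm of $W'Q_\eta U'$ is at most $2Km$. On $\ell_1^p(E)$ the nuclear norm dominates the sum of the norms of the diagonal blocks, as one checks on operators of rank one. So $\|W'_iQ_\eta U'_i\|\leq1/4$ for some $i$.

As $b\to\infty$, the operators $Q_{\eta(\cdot-b)}$ tend strongly to the identity. For large $b$, the function $\theta=\eta(\cdot-b)-\eta$ therefore satisfies $\|W'_iQ_\theta U'_i-\id_E\|\leq1/2$. Composing $W_i'$ with the inverse of $W'_iQ_\theta U'_i$ proves the claim.

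Apply the claim successively to the spaces $E_n$, obtaining $\theta_n,U_n,W_n$ with the supports of the $\theta_n$ at mutual distances at least $3$. Put $\zeta_n=(1-\dist(\cdot,\supp\theta_n))_+$. The operator $(x_n)\mapsto\sum Q_{\theta_n}U_nx_n$ from $\cj$ to $\fz(M)$ has the left inverse $\mu\mapsto(W_nQ_{\zeta_n}\mu)_n$, which is bounded by \eqref{annuli}. So each of the two spaces is isomorphic to a complemented subspace of the other. Since $\cj\simeq\ell_1(\cj)$, Pe{\l}czy\'nski's decomposition method applies.
\end{proof}

\section{The Lipschitz-free space of a product of two trees}

Here we realize the free space of an arbitrary finite graph inside $\fz(T\times T)$. We give $T\times T$ the sum metric. The construction takes place in the following subset.

\begin{defn}
The \emph{lamplighter space} $\Lambda$ is the set of pairs $(n,\omega)$, where $n\in\zz$ and $\omega$ is a finite subset of $\zz$. The distance $\rho((n,\omega),(n',\omega'))$ is the length of the shortest interval containing $n$, $n'$ and all the intervals $[i,i+1]$ with $i\in\omega\sd\omega'$.
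\end{defn}

The moves $(n,\omega)\mapsto(n\pm1,\omega)$ and $(n,\omega)\mapsto(n,\omega\sd\{n\})$ define the usual word metric of $\zz_2\wr\zz$, which lies between $\rho$ and $4\rho$.

We recall the classical embedding of $\Lambda$ into $T\times T$ (see \cite{Woe}). The pairs $(n,\alpha)\in\Lambda$ with $\alpha\subset(-\infty,n)$ form a $3$-regular tree when $(n,\alpha)$ is joined to $(n-1,\alpha\setminus\{n-1\})$. So do the pairs with $\alpha\subset[n,\infty)$, when $(n,\alpha)$ is joined to $(n+1,\alpha\setminus\{n\})$. Send $(n,\omega)$ to
$$\big((n,\omega\cap(-\infty,n)),\ (n,\omega\cap[n,\infty))\big).$$
If $[a,b]$ is the interval in the definition of $\rho$, the distances in the two trees are $n+n'-2a$ and $2b-n-n'$. So $(\Lambda,2\rho)$ is isometric to a subset of $T\times T$.

\begin{thm}\label{wires}
For every finite connected graph $H$ and every $\eps>0$, there is a subset $Z$ of $\Lambda$ such that $\fz(H)$ is a $(1+\eps)$-factor of $\fz(Z)$.
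\end{thm}

\begin{proof}
Let $H$ have vertex set $V$, base point $o$, diameter $D$ and edges $e_0,\dots,e_{m-1}$, where we may assume $m\geq1$. Extend the list of edges periodically by $e_{l+m}=e_l$. Let $N,B\geq2$ be integers, to be chosen large. For $1\leq k\leq N$ put
$$r_k=NB^k,\qquad P_k=2mr_k.$$

\emph{The wires.} For $0\leq l<mr_N/r_k$ let
$$s_{k,l}=2lr_k+k,\qquad S_{k,l}=\{s_{k,l},\ s_{k,l}+r_k\}.$$
The elements of $S_{k,l}$ are congruent to $k$ modulo $N$, and it follows that all the pairs $S_{k,l}$ are disjoint. In the vector space $\zz_2^V$ with basis $V$, write $\partial e=u+v$ for an edge $e=uv$. We say that a set $\bigcup_{l\in A}S_{k,l}$ has \emph{colour} $u\in V$ if
$$\sum_{l\in A}\partial e_l=u+o.$$
Let $\Omega_k$ be the family of those unions which have a colour. The empty set has colour $o$. If $e_l=uv$, then $\omega\mapsto\omega\sd S_{k,l}$ is a bijection from the sets of colour $u$ onto those of colour $v$. As $H$ is connected, all colours occur equally often in $\Omega_k$.

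Suppose that $\omega,\omega'\in\Omega_k$ have colours $u\neq v$ and index sets $A,A'$. In the multigraph with edges $e_l$, $l\in A\sd A'$, the only vertices of odd degree are $u$ and $v$. They lie in the same component, so $|A\sd A'|\geq d_H(u,v)$. Thus $\omega\sd\omega'$ contains at least $2d_H(u,v)$ points of $k+r_k\zz$, and
\begin{equation}\label{separation}
\diam(\omega\sd\omega')\geq r_k\,d_H(u,v).
\end{equation}

Let $\Omega$ consist of the disjoint unions $\omega=\omega_1\cup\dots\cup\omega_N$ with $\omega_k\in\Omega_k$, and let $c_k(\omega)$ be the colour of $\omega_k$. For the uniform probability on $\Omega$, the variables $c_1,\dots,c_N$ are independent and uniform on $V$. We take $Z=\zz\times\Omega$. Its wires are the lines $\zz\times\{\omega\}$.

For $u\in V$ and an integer $0\leq t<P_k$, let $p_k(u,t)$ be the uniform probability on
$$\{(n,\omega)\in Z\ :\ 0\leq n<P_N,\quad n\equiv t \bmod P_k,\quad c_k(\omega)=u\}.$$

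\emph{Transport between wires.} Let $e_j=uv$, with $0\leq j<m$. Then $s_{k,j}<P_k$. Every $n\in[0,P_N)$ congruent to $s_{k,j}$ modulo $P_k$ equals some $s_{k,l}$ with $e_l=e_j$. The map
$$(s_{k,l},\omega)\longmapsto(s_{k,l},\omega\sd S_{k,l})$$
carries $p_k(u,s_{k,j})$ to $p_k(v,s_{k,j})$ and moves each point a distance $r_k+1$. Therefore
\begin{equation}\label{jump}
\frac1{r_k}\,\|p_k(u,s_{k,j})-p_k(v,s_{k,j})\|\leq1+\frac1B.
\end{equation}

\emph{Transport along wires.} Let $\nu$ be the uniform probability on $\{0,\dots,P_N-1\}\times\Omega$. On its support, $p_k(u,t)$ has density $P_k|V|$ with respect to $\nu$. By telescoping,
$$\frac{p_k(u,s_{k,j})-p_k(u,0)}{r_k}=\int w_{k,j,u}(n,\omega)\,\big(\delta_{(n+1,\omega)}-\delta_{(n,\omega)}\big)\,d\nu(n,\omega).$$
Here $w_{k,j,u}(n,\omega)$ equals $2m|V|$ if $c_k(\omega)=u$ and the remainder of $n$ modulo $P_k$ is less than $s_{k,j}$, and it vanishes otherwise. The point is that neither $\nu$ nor the bound $2m|V|$ depends on $k$. For independent uniform signs $\sigma_1,\dots,\sigma_N$ we get
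$$\ee\Big\|\sum_{k=1}^N\sigma_k\frac{p_k(u,s_{k,j})-p_k(u,0)}{r_k}\Big\|
\leq\int\ee\Big|\sum_{k=1}^N\sigma_kw_{k,j,u}\Big|\,d\nu\leq2m|V|\sqrt N.$$
There are $2m$ pairs $(j,u)$ with $0\leq j<m$ and $u\in e_j$. We may thus fix signs such that
\begin{equation}\label{cancel}
\sum_{j=0}^{m-1}\sum_{u\in e_j}\Big\|\sum_{k=1}^N\sigma_k\frac{p_k(u,s_{k,j})-p_k(u,0)}{r_k}\Big\|\leq4m^2|V|\sqrt N.
\end{equation}

\emph{The two operators.} Define $J:H\to\fz(Z)$ and $\Phi:Z\to\fz(H)$ by
$$J(u)=\frac1N\sum_{k=1}^N\sigma_k\frac{p_k(u,0)-p_k(o,0)}{r_k},\qquad
\Phi(n,\omega)=\sum_{k=1}^N\sigma_kr_k\,\delta_{c_k(\omega)},$$
where $\delta_o=0$ in $\fz(H)$. The Lipschitz constant of $J$ is attained on an edge, so \eqref{jump} and \eqref{cancel} give
$$\|\widehat J\|\leq1+\frac1B+\frac{4m^2|V|}{\sqrt N}.$$
If $\Phi(n,\omega)\neq\Phi(n',\omega')$, let $k$ be the largest index for which the colours $u=c_k(\omega)$ and $v=c_k(\omega')$ differ. By \eqref{separation},
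\begin{align*}
\|\Phi(n,\omega)-\Phi(n',\omega')\|&\leq r_kd_H(u,v)+D\sum_{i<k}r_i\\
&\leq\Big(1+\frac D{B-1}\Big)\rho\big((n,\omega),(n',\omega')\big).
\end{align*}
Hence $\|\widehat J\|\,\|\widehat\Phi\|\leq1+\eps$ when $N$ and $B$ are large.

Finally, for $i\neq k$ the law of $c_i$ under $p_k(u,0)$ does not depend on $u$. It follows that $\widehat\Phi(p_k(u,0)-p_k(o,0))=\sigma_kr_k\delta_u$. So $\widehat\Phi(J(u))=\delta_u$ for all $u$, which means that $\widehat\Phi\widehat J=\id$.
\end{proof}

\begin{cor}\label{product}
If $\Lambda$ embeds quasi-isometrically into $M$, then $\fz(M)$ is locally universal. If moreover $M$ is locally finite, then $\fz(M)\simeq\cj$. In particular,
$$\fz(T\times T)\simeq\fz(\zz_2\wr\zz)\simeq\cj.$$
\end{cor}

\begin{proof}
The map $(n,\omega)\mapsto(qn,\ q\omega+\{0,\dots,q-1\})$ multiplies all distances in $\Lambda$ by $q$. Precomposing with it for a large integer $q$ makes the given embedding bi-Lipschitz. Its image $Y$ then has finite Nagata dimension. By Theorems \ref{wires} and \ref{extension}, condition (3) of Proposition \ref{graphs} holds. The rest follows from Proposition \ref{johnson}.
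\end{proof}

The theorem also has a purely metric consequence. Recall that the $1$-Wasserstein distance between two finitely supported probabilities is the norm of their difference in the free space.

\begin{cor}
For every $\eps>0$, every finite metric space embeds with distortion at most $1+\eps$ into the $1$-Wasserstein space of $T\times T$.
\end{cor}

\begin{proof}
By the rounding used in Proposition \ref{graphs}, it suffices to treat a graph $H$. The map $J$ above has distortion at most $1+\eps$. Add to all the measures $J(u)$ one finitely supported measure which makes them positive, and divide by their common mass.
\end{proof}

\section{Lipschitz-free spaces of solvable groups}

We now prove the main result. We do not look for a copy of $\Lambda$ in the group itself. Instead, we show that a suitable quotient contains either $\Lambda$ or large pieces of Hilbert space, and that local universality lifts from this quotient.

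A finitely generated group $G$ carries a left-invariant word metric, with word length $|g|_G$. Its quotients are generated by the images of the generators of $G$.

The map in the first proposition is of the kind used by Gournay and Le Coz \cite{GL} to construct regular maps from $\zz_2\wr\zz$ to metabelian groups; see also \cite[Section 3]{HMT}.

\begin{prop}\label{affine}
Let $G$ be finitely generated, and let $t,a\in G$ be such that the elements $a_i=t^iat^{-i}$, $i\in\zz$, commute. Suppose that $\langle t,a\rangle$ acts on a finitely generated field $\kk$ by affine maps $z\mapsto\alpha(g)z+\beta(g)$, and that:

\textup{(1)} $\lambda=\alpha(t)$ is not a root of unity, and $a$ acts as a nontrivial translation;

\textup{(2)} for each absolute value on $\kk$, there is $C$ with $|\alpha(g)|+|\beta(g)|\leq C^{1+|g|_G}$ for all $g\in\langle t,a\rangle$.

\noindent Then $\Lambda$ embeds quasi-isometrically into $G$.
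\end{prop}

\begin{proof}
An affine change of coordinate preserves the hypotheses, so we may assume that $\beta(t)=0$ and $\beta(a)=1$.

There are absolute values on $\kk$ with $|\lambda|_1>1>|\lambda|_2$. Indeed, if $\lambda$ is transcendental over the prime field, use the places $\infty$ and $0$ of the rational function field it generates. Otherwise $\kk$ has characteristic zero, and Kronecker's theorem and the product formula provide two such places of $\qq(\lambda)$. In both cases the absolute values extend to $\kk$. Choose $q$ with $|\lambda^q|_1\geq3$ and $|\lambda^q|_2\leq1/3$, and put
$$\Theta(n,\omega)=\Big(\prod_{i\in\omega}a_{qi}\Big)t^{qn}.$$
The generating moves of $\Lambda$ multiply $\Theta$ on the right by $t^{\pm q}$ or $a^{\pm1}$. So $\Theta$ is Lipschitz.

For $g=\Theta(n,\omega)^{-1}\Theta(n',\omega')$ and $S=\omega\sd\omega'$, we have
$$\alpha(g)=\lambda^{q(n'-n)},\qquad\beta(g)=\sum_{i\in S}\pm\lambda^{q(i-n)}.$$
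If $S\neq\emptyset$, the choice of $q$ gives
$$|\beta(g)|_1\geq\tfrac12|\lambda^q|_1^{\max S-n},\qquad|\beta(g)|_2\geq\tfrac12|\lambda^q|_2^{\min S-n}.$$
By (2), the numbers $|n-n'|$, $\max S-n$ and $n-\min S$ are bounded above by a fixed multiple of $1+|g|_G$. Hence so is $\rho((n,\omega),(n',\omega'))$.
\end{proof}

\begin{defn}
For a subgroup $A$ of a finitely generated group $G$, let $\hx_G(A)$ be the vector space of homomorphisms $\chi:A\to\rr$ which satisfy $|\chi(a)|\leq C|a|_G$ for some $C$ and all $a\in A$.
\end{defn}

This space measures the obstruction met by the usual averaging argument with an invariant mean.

\begin{prop}\label{quotient}
Let $A$ be an amenable normal subgroup of a finitely generated group $G$. If $\hx_G(A)$ is finite-dimensional, then $\lipz(G/A)$ is isometric to a complemented subspace of $\lipz(G)$.
\end{prop}

\begin{proof}
The base point is the identity. Let $Y$ be the space of those $f\in\lipz(G)$ with $f(hx)=f(h)+f(x)$ for all $h\in A$ and $x\in G$. Let $\mathfrak m$ be a right-invariant mean on $A$. For $f\in\lipz(G)$ and $x\in G$, the function $a\mapsto f(ax)-f(a)$ is bounded, and we put
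$$Pf(x)=\mathfrak m\big(a\mapsto f(ax)-f(a)\big).$$
Left invariance of the metric gives $\|Pf\|\leq\|f\|$. Right invariance of the mean gives $Pf(hx)-Pf(h)=Pf(x)$ for $h\in A$. As $P$ fixes $Y$ pointwise, it is a projection onto $Y$.

Restriction to $A$ maps $Y$ into $\hx_G(A)$. Its kernel is closed and of finite codimension, hence complemented in $Y$. This kernel consists of the functions which are constant on the cosets of $A$, so it is isometric to $\lipz(G/A)$.
\end{proof}

When the obstruction is infinite-dimensional, it supplies another system of wires.

\begin{prop}\label{abelian}
If a finitely generated group $G$ has an abelian subgroup $A$ such that $\hx_G(A)$ is infinite-dimensional, then $\fz(G)$ is locally universal.
\end{prop}

\begin{proof}
We first show that every finite subset of $\ell_2$ embeds into $G$ with distortion at most $2$, after rescaling. Given $n$, choose $\chi_1,\dots,\chi_n\in\hx_G(A)$ and $a_1,\dots,a_n\in A$ such that the matrix $(\chi_i(a_j))$ is invertible. For $z\in\zz^n$ write $a^z=\prod a_j^{z_j}$. Since $A$ is abelian,
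$$\tau(z)=\lim_{q\to\infty}\frac{|a^{qz}|_G}{q}$$
extends to a seminorm on $\rr^n$. It dominates positive multiples of the $n$ independent forms $z\mapsto\chi_i(a^z)$, so it is a norm. For $z,z'$ in a finite subset of $\qq^n$, we have $d(a^{qz},a^{qz'})/q\to\tau(z-z')$ as $q\to\infty$ through common denominators. As $n$ is arbitrary, Dvoretzky's theorem gives the assertion.

Now let $H$ be a finite connected graph with base point $o$ and diameter $D\geq1$. Draw it in $\rr^3$ with straight edges and with vertices $x_u$ in general position, so that edges meet only at common endpoints. Dilate the drawing by a large factor, and remove an open segment of length $1$ from the middle of each edge. What remains is a union $\Gamma$ of stars $\Gamma_u\ni x_u$. For a large enough factor,
$$\dist(\Gamma_u,\Gamma_v)\geq d_H(u,v).$$
Each edge $uv$ leaves two tips $x_{uv}\in\Gamma_u$ and $x_{vu}\in\Gamma_v$ at distance $1$. Let $\ell$ be the length of $\Gamma$ and $\pi$ its normalized length measure. Fix $N>4\ell^2$, and put $r_k=(4DN+1)^k$.

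Let $y_1,\dots,y_N$ be independent with law $\pi$, and put $y=(r_1y_1,\dots,r_Ny_N)$, a point of the Euclidean space $(\rr^3)^N$. Let $p_k(x)$ be the law of $y$ when $y_k$ is replaced by $x$. Define
$$J(u)=\frac1N\sum_{k=1}^N\frac{p_k(x_u)-p_k(x_o)}{r_k}.$$
For an edge $uv$ we have $\|p_k(x_{uv})-p_k(x_{vu})\|\leq r_k$. If $f$ is smooth and $1$-Lipschitz, with partial gradients $\nabla_kf\in\rr^3$, integration along $[x_u,x_{uv}]$ gives
$$\Big|\sum_{k=1}^N\frac1{r_k}\int f\,d\big(p_k(x_{uv})-p_k(x_u)\big)\Big|\leq\ell\,\ee\sum_{k=1}^N|\nabla_kf(y)|\leq\ell\sqrt N.$$
Thus $\|J(u)-J(v)\|\leq1+2\ell/\sqrt N<2$. This strict inequality persists when $\pi$ is replaced by a sufficiently close finitely supported probability on $\Gamma$. After this replacement, $J$ is a $2$-Lipschitz map from $H$ into $\fz(Z)$, for a finite set $Z\subset\prod_kr_k\Gamma$.

We next construct a left inverse. The map equal to $\delta_u$ on the $\frac13$-neighbourhood of each $\Gamma_u$ is $3$-Lipschitz. Extend it by Theorem \ref{extension}, and compose with the radial retraction onto the ball of radius $D$. This gives a $C$-Lipschitz extension $\varphi:\rr^3\to\fz(H)$ bounded by $D$, where $C$ is an absolute constant. Put $b(x)=(1-4\dist(x,\Gamma))_+$ and
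$$\Phi(z_1,\dots,z_N)=\sum_{k=1}^Nr_k\,\varphi(z_k/r_k)\prod_{j>k}b(z_j/r_j).$$
Given $z$, let $l$ be the largest index with $\dist(z_l/r_l,\Gamma)\geq1/3$, or let $l=0$ if there is none. Near $z$, the terms with $k<l$ vanish, and the factors $\varphi(z_k/r_k)$ with $k>l$ are constant. For the norm $\max_k|z_k|$, the local Lipschitz constant of $\Phi$, and hence the global one, is therefore at most
$$C+\sum_{k=1}^NDr_k\sum_{j>k}\frac4{r_j}\leq C+1.$$
On $Z$ all the factors $b$ equal $1$. Independence of the coordinates then gives $\widehat\Phi(J(u))=\delta_u$.

Rescale the metric of $G$, which does not change $\fz(G)$ isometrically, and choose $\psi:Z\to G$ with $|z-z'|\leq d(\psi(z),\psi(z'))\leq2|z-z'|$. Extend each of the $3N$ real coordinates of $\psi^{-1}$ to a $1$-Lipschitz function on $G$. The resulting map $R:G\to(\rr^3)^N$ is $\sqrt3$-Lipschitz for the norm $\max_k|z_k|$. The operator induced by $\Phi\circ R$ is a left inverse of $\psi_*\widehat J$, where $\psi_*$ denotes push-forward. So $\fz(H)$ is a $4\sqrt3(C+1)$-factor of $\fz(G)$, and Proposition \ref{graphs} applies.
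\end{proof}

The last ingredient is a theorem of Groves, in the form proved by Breuillard \cite[Theorem 1.6 and Section 5]{Bre}: \emph{a finitely generated solvable group which is not virtually nilpotent has a subgroup of finite index with a homomorphism into the affine group of a field, whose image is not virtually nilpotent.}

\begin{thm}\label{solvable}
Let $G$ be a finitely generated virtually solvable group of exponential growth. Then $\fz(G)$ is isomorphic to $\cj$.
\end{thm}

\begin{proof}
By Proposition \ref{johnson}, it suffices to show that $\fz(G)$ is locally universal. A subgroup of finite index is undistorted, and a nearest-point map is a Lipschitz retraction onto it. Its free space is thus complemented in $\fz(G)$, and we may pass to such a subgroup. Since $G$ is not virtually nilpotent, we may assume that it is solvable and acts on a field $\kk$ by affine maps $z\mapsto\alpha(g)z+\beta(g)$, with an image which is not virtually nilpotent. We take $\kk$ to be generated by the coefficients of the generators of $G$.

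Let $G^{(j)}$ be the derived series, with $G^{(0)}=G$. It reaches the trivial group, so there is a least $j\geq2$ for which $\hx_G(G^{(j)})$ is finite-dimensional. Put $Q=G/G^{(j)}$. By Propositions \ref{quotient} and \ref{graphs}, it suffices to show that $\fz(Q)$ is locally universal.

Suppose that $j=2$. The affine group is metabelian, so the action factors through $Q$. The finitely generated abelian group $\alpha(Q)$ is infinite, for otherwise the image of the action would be virtually abelian. Choose $t\in Q$ such that $\alpha(t)$ has infinite order. The image is not abelian, so some $a\in[Q,Q]$ acts as a nontrivial translation. The conjugates of $a$ commute, because $[Q,Q]$ is abelian. Condition (2) of Proposition \ref{affine} follows from submultiplicativity of matrix norms. Hence $\Lambda$ embeds quasi-isometrically into $Q$, and Corollary \ref{product} applies.

Suppose that $j>2$. Then $\hx_G(G^{(j-1)})$ is infinite-dimensional. Each of its elements factors through the abelian subgroup $A=G^{(j-1)}/G^{(j)}$ of $Q$. For $a\in A$, the length $|a|_Q$ is the least length of a lift of $a$, and all these lifts lie in $G^{(j-1)}$. So the induced homomorphisms belong to $\hx_Q(A)$. This space is therefore infinite-dimensional, and Proposition \ref{abelian} applies.
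\end{proof}

By the Milnor--Wolf theorem, this covers every finitely generated solvable group which is not virtually nilpotent.

\section{Other Lipschitz-free spaces isomorphic to $\cj$}

We finish by combining Corollary \ref{product} with known embeddings. For lattices, only the two extreme isomorphism types occur.

\begin{thm}\label{lattices}
Let $G$ act properly and cocompactly by isometries on a symmetric space $X$ of non-compact type. If $X$ has rank one, then $\fz(G)\simeq\ell_1$. Otherwise $\fz(G)\simeq\cj$.
\end{thm}

\begin{proof}
The group $G$ is finitely generated and quasi-isometric to $X$. In rank one it is infinite and hyperbolic, and the statement is Gartland's theorem \cite{Gar}. Bensaid and Nguyen \cite{BN} proved that a symmetric space of non-compact type and rank $n$ contains a quasi-isometric copy of the product of $n$ hyperbolic planes. For $n\geq2$ it therefore contains one of $T\times T$, and Corollary \ref{product} applies.
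\end{proof}

For these groups, then, embeddability of $\fz(G)$ into $L_1$, finite cotype of $\fz(G)$ and hyperbolicity of $G$ are equivalent.

\begin{prop}
The space $\fz(G)$ is isomorphic to $\cj$ in each of the following cases.

\textup{(1)} $G$ is a product of two non-amenable finitely generated groups.

\textup{(2)} $G$ is a Baumslag--Solitar group $BS(m,n)$ with $mn\neq0$ and $|m|\neq|n|$.

\textup{(3)} $G=SL_n(\zz)$ with $n\geq3$.
\end{prop}

\begin{proof}
We check that $\Lambda$ embeds quasi-isometrically into $G$. In case (1), each factor contains a bi-Lipschitz copy of $T$, by a theorem of Benjamini and Schramm \cite{BS}. In case (2), \cite[Theorem 3.1]{HMT} gives a quasi-isometric embedding of the Diestel--Leader graph $DL(2,2)$, which is a Cayley graph of $\zz_2\wr\zz$.

In case (3), let $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Take $t=\mathrm{diag}(L,I_{n-2})$, and let $a$ be the elementary matrix with entry $1$ in position $(1,3)$. The conjugates $t^iat^{-i}$ commute. Each $g\in\langle t,a\rangle$ has upper left $3\times3$ block $\left(\begin{smallmatrix}L^j&v\\0&1\end{smallmatrix}\right)$, with $j\in\zz$ and $v\in\zz^2$. Let $\xi=(1,\xi_2)$ be a row vector over $\qq(\sqrt5)$ with $\xi L=\lambda\xi$, where $\lambda=(3+\sqrt5)/2$. Then $\alpha(g)=(\xi L^j)_1=\lambda^j$ and $\beta(g)=\xi v$ define an affine action. Both are fixed linear combinations of the entries of $g$, which are integers of size at most exponential in $|g|_G$. So Proposition \ref{affine} applies.
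\end{proof}

Let $G$ be any of the groups for which we have shown $\fz(G)\simeq\cj$. By Proposition \ref{johnson}, $\fz(G)$ contains a complemented copy of $\fz(M)$ for every locally finite $M$, and in particular of $\fz(\zz^n)$ for every $n$. Johnson \cite{J2} proved that $\cj^*$ contains a complemented copy of the dual of every separable Banach space. The same is therefore true of $\lipz(G)$, which consequently fails the approximation property.

Our arguments give no information on groups of polynomial growth. They also leave open the isomorphism type of $\fz(T\times\zz)$, where only one of the two trees branches.

\end{document}
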